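\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\inv}{^{-1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\mathop{\mathrm{Sym}}\nolimits}
\newcommand{\lab}{\mathop{\mathrm{lab}}\nolimits}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\numberwithin{equation}{section}

\title{A group algebra whose Jacobson radical is not nil}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16S34, 16N20, 20C07}

\begin{document}

\begin{abstract}
The Jacobson radical of a group algebra over an uncountable field is nil, by a theorem of Amitsur. We show that this fails over the field with two elements. The group is finitely generated and is an extension of a locally finite group by $\Z$. It has a normal subgroup that acts trivially in all irreducible representations over a field of characteristic $2$ exactly when that field is algebraic over $\mathbb F_2$.
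\end{abstract}

\maketitle

\section{Introduction}
The Jacobson radical $J(R)$ of a ring contains every nil ideal. Amitsur~\cite{Am56} proved that it is itself nil when $R$ is a finitely generated algebra over an uncountable field. It follows that $J(KG)$ is nil for every group $G$ if $K$ is uncountable. Whether $J(KG)$ is nil over all fields has been a basic difficulty in the semiprimitivity problem since the work of Amitsur~\cite{Am59} and Passman~\cite{Pa62}.

The answer is positive for locally finite groups, and Zalesskii~\cite{Za} proved it for solvable groups. Passman conjectured that $J(KG)$ always equals a certain locally nilpotent ideal $N^*(KG)$; see~\cite{Pabook,Pasurvey}. Algebras with a non-nil radical were found by Beidar~\cite{Be} in the finitely generated case, and recently by Gubarev~\cite{Gu} in the finitely presented case, but these are not group algebras. We answer the question, and hence also Passman's conjecture, in the negative.

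\begin{theorema}
There is a finitely generated group $G$ such that $J(\mathbb F_2G)$ is not nil.
\end{theorema}

The example is elementary amenable, and its radical is sensitive to the field and not only to the characteristic. Write $\omega(V)$ for the augmentation ideal of a group $V$.

\begin{theoremb}
There is a finitely generated (locally finite)-by-$\Z$ group $G$ with an elementary abelian normal $2$-subgroup $V$ such that, for every field $K$ of characteristic $2$:
\begin{enumerate}
\item the ideal $\omega(V)KG$ is not nil;
\item it is contained in $J(KG)$ if and only if $K$ is algebraic over $\mathbb F_2$.
\end{enumerate}
\end{theoremb}

We do not treat odd characteristic. Since $G$ has $2$-torsion, the non-modular semiprimitivity problem is not affected.

The group is a limit of groups that move particles along a line, each particle carrying a lamp. A long product of elements of $\omega(V)KG$ vanishes if it lights too few distinct lamps. This is a condition on inverted orbits in the sense of Bartholdi and Erschler~\cite{BE}. We install a filter that recycles the particles unless the product spells certain prescribed words, and we arrange that the contributions of those words cancel. The cancellation rests on the pigeonhole principle over $\mathbb F_2$, and so a transcendental scalar escapes it.

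Several ingredients have antecedents. Locally finite-by-cyclic groups are built by successive approximation in~\cite{OOS}, and the reflection of orbits on a line is central to~\cite{Ne}. Our treatment of products that change direction adapts Hennie's crossing sequences~\cite{He}. Treating countably many elements one by one while preserving a generic one is familiar from Smoktunowicz's work on nil rings~\cite{Sm}.

Section~2 introduces the approximating groups and Section~3 the filter. Section~4 selects the prescribed words, Section~5 builds the next approximation from them, and Section~6 proves the cancellation. The last two sections deduce the theorems.

\section{Machines and their algebras}
Put $k=\mathbb F_2$. Groups act on the right. Let $U=\{1,u_1,u_2,u_3\}$ be the Klein four-group, let $H=\Sym(3)$ and let $S=U\rtimes H$. Set $\pi=(1\,2)$, $\pi'=(2\,3)$ and $\zeta=u_1+u_3\in\omega(U)$. Let $\chi\colon U\to k$ be the characteristic function of $\{u_1,u_2\}$. Then, for $u\in U$,
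\begin{equation}\label{eq:erase}
(1+\pi)u(1+\pi)=\chi(u)(u_1+u_2)(1+\pi),\qquad \pi'(\zeta+\pi\zeta\pi)\pi'=\zeta .
\end{equation}

Let $A=k^{17}$ and $D=A\times A$. Let $\Gamma$ be the free product of $U$ and the free group on $\{x_d\mid d\in D\}$. We grade $\Gamma$ by $\deg U=0$ and $\deg x_d=1$, and put $x=x_0$. Let $\Gamma_n$ be generated by the conjugates of $U$ and of the elements $x_dx\inv$ under $x^i$ with $|i|\le n$. The union of the $\Gamma_n$ is the kernel of the degree map.

A \emph{labelled permutation} of a set $X$ is an element of a restricted wreath product $T\wr\Sym(X)$. We picture a particle with a label in $T$ at each position of $X$. A labelled permutation moves the particles and multiplies their labels on the right. A \emph{line} is the disjoint union of $\Z$ and a finite set.

A \emph{machine} consists of a \emph{main} line $X$, an \emph{auxiliary} line $X'$ and a homomorphism
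\[\Gamma\to\mathcal W=(S\wr\Sym(X))\times(D\wr\Sym(X')).\]
We require that $U$ act by multiplying the label at one position of $X$, that each $x_d$ have its labels on $X$ in $H$, and that each $x_d$ agree with $i\mapsto i+1$ outside a finite subset of each line. Two machines \emph{agree on $\Gamma_n$} if their kernels have the same intersection with $\Gamma_n$. Let $\mathfrak J$ be the ideal of $k\mathcal W$ generated by $\omega(\bigoplus_XU)$.

\begin{Lemma}\label{l:capacity}
Fix a machine.
\begin{enumerate}
\item Let $C\subseteq X$ be finite, $g_i\in\mathcal W$ and $\lambda_i\in\omega(U^C)^{e_i}$. If at most $n$ distinct particles occupy $C$ at the moments when the $\lambda_i$ are applied, and $\sum e_i>2n$, then $\lambda_1g_1\cdots\lambda_jg_j=0$.
\item The image of $\Gamma_n$ is finite. There is a constant $c$ such that the image of $k\Gamma_n$ meets $\mathfrak J^e$ trivially whenever $e>4n+c$.
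\end{enumerate}
\end{Lemma}
\begin{proof}
We have $\omega(U^n)^{2n+1}=0$. For (1), move all the $g_i$ to the right. For (2), note that $\Gamma_n$ is supported on $2n+O(1)$ positions of each line.
\end{proof}

A \emph{core} of a line consists of its finite part and an interval $[c_-,c_+]$ so long that the generators are standard outside it. The elements of a core are \emph{slots}, and the rest of the line is the \emph{belt}. Given cores $C\subseteq X$ and $C'\subseteq X'$, put
\[\Phi=(H\wr\Sym(C))\times(D\wr\Sym(C')),\qquad \Delta=U^C\rtimes\Phi .\]

A \emph{letter} is an element $a=(c,\mu,c',b)$ of $\mathcal A=C\times H\times C'\times D$. It acts by advancing both belts one place. On the main line, the particle in slot $c$ leaves to the right with its label multiplied by $\mu$, and the next particle from the left enters slot $c$ with its label multiplied by $\mu\inv$. The auxiliary line is treated in the same way using $c'$ and $b$. The other slots are fixed.

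Conjugation by $\Phi$ permutes the letters. It permutes the pairs $(c,\mu)$ and the slots $c'$, and it adds to $b$ an amount that depends on $c'$. We have $x_d=\phi_da_0$ with $\phi_d\in\Phi$, where $a_0$ uses the slot $c_-$ of each core and trivial labels.

\begin{Lemma}\label{l:agree}
Given a machine $M$ and $n$, the following holds for all sufficiently large cores. Suppose that $\Delta$ and the letters act on the lines of another machine $M'$, with $x_d=\phi_da_0$ and with $U$ acting through $\Delta$ as in $M$. Assume that $\Delta$ acts faithfully, that $\Phi$ conjugates the letters as in $M$, and that each letter commutes with the copies of $U$ at the slots that it does not use. Then each element of $\Gamma_n$ acts by the same element of $\Delta$ in $M$ and in $M'$.
\end{Lemma}
\begin{proof}
Take cores such that $\Gamma_n$ is supported, in $M$, on slots other than the two slots $c_-$. An element of $\Delta$ with such support commutes with $a_0$ in both machines. By induction on $|i|\le n$, the generator $x^iyx^{-i}$ of $\Gamma_n$ therefore acts as $\phi_0^iy\phi_0^{-i}$ in both.
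\end{proof}

We next formulate the property to be carried from one machine to the next. An \emph{input} is a sequence $\mathbf d\in D^{\Z}$. Given also $\mathbf v\in U^{\Z}$, we run the bi-infinite word $\cdots v_ix_{d_i}v_{i+1}x_{d_{i+1}}\cdots$. On each line one particle arrives from the far left at each step, with trivial label. It either stays forever, or leaves to the far right with some delay and some label.

Prescribe a delay for each line. We call $\mathbf d$ \emph{punctual} if every arriving particle leaves with the prescribed delay and, on the main line, with a label in $U$. This does not depend on $\mathbf v$. The labels on the auxiliary line then form the \emph{output} $(\sigma,\beta)\in A^{\Z}\times A^{\Z}$. If $\mathbf d$ is punctual and $n$-periodic, let
\[\lab(\mathbf d)\in k[U^{\Z/n}]=(kU)^{\otimes n}\]
be the sum of the sequences of labels on the main line, over the $2^n$ choices of an $n$-periodic $\mathbf v$ with entries in $\{u_1,u_3\}$.

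Put $\nu(d)=1$ if the second coordinate of $d$ is nonzero, and $\nu(d)=0$ otherwise. For $n$-periodic sequences, $\nu(\mathbf d)$ is the sum over one period and $|\beta|$ is the number of nonzero entries in one period.

A machine is \emph{alive} if there are delays, a power $L_0$ of $2$ and an $L_0$-periodic set $P\subseteq\Z$ of density greater than $1/2$ with the following property. Let $n$ be a multiple of $L_0$, and let $\sigma\neq0$ be $n$-periodic and supported on $L_0\Z$. Then there is $0\ne\kappa\in k[t]$ such that, for each $n$-periodic $\beta$ supported on $P$,
\begin{equation}\label{eq:alive}
\sum_{\mathbf d}t^{\nu(\mathbf d)}\lab(\mathbf d)=\kappa\,t^{|\beta|}\,\zeta^{\otimes n}.
\end{equation}
The sum is over the $n$-periodic punctual inputs with output $(\sigma,\beta)$. Inputs can be translated, so the choice of origin for the output does not matter.

\begin{Lemma}\label{l:alive}
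Some machine is alive. In any machine that is alive, the element $\alpha(t)=\sum_{d\in D}t^{\nu(d)}\zeta x_d$ of $k[t]\Gamma$ has non-nilpotent image.
\end{Lemma}
\begin{proof}
Take $X=X'=\Z$. Let $U$ act at $0\in X$, and let $x_d$ add $d$ at $0\in X'$ and then shift both lines. The output equals the input, so \eqref{eq:alive} holds with $L_0=1$, $P=\Z$ and $\kappa=1$.

The fate of the particles under a periodic word depends only on the image in $\mathcal W$ of one period. Hence the left side of \eqref{eq:alive} is a linear function of the image of $\alpha(t)^n$. The right side is nonzero.
\end{proof}

We shall modify machines as follows. Suppose that the letters act on a finite set with a base point $*$. To \emph{install} this set, identify $*$ with a position on a belt, called its \emph{gate}. A letter now acts first on the set and then advances the belt. Thus a particle delivered to the gate travels in the set until it first returns to $*$, and then it continues along the belt.

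\section{A filter}
In this section $\mathcal B$ is a finite alphabet on which a group $\Psi$ acts, and $Z\subseteq\mathcal B^{\Z}$ is a set of $m$-periodic sequences invariant under $\Psi$ and under translation. Finite subwords of elements of $Z$ are called \emph{legal}. Fix a multiple $m'\ge3m$ of $m$ and put $g=16m'$.

\begin{Lemma}\label{l:hall}
The group $F(\mathcal B)\rtimes\Psi$ acts on a finite set $Y'$ with a $\Psi$-fixed base point $*$ and a $\Psi$-invariant degree map to $\Z/m'$, raised by $1$ by each letter, so that:
\begin{enumerate}
\item a positive word of length $m'$ fixes $*$ if and only if it is legal;
\item a nonempty reduced word of length at most $g$ that fixes $*$ begins with a legal word of length $m'-m$ or with the inverse of one.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $F_1$ be generated by the legal words of length $m'$. Distinct generators share no prefix or suffix of length $m$. So fewer than $m$ letters cancel at each end of a factor in a reduced product of generators. Thus (1) and (2) hold for membership in $F_1$.

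Finitely generated subgroups of free groups are closed in the profinite topology~\cite{Ha}. Choose a characteristic subgroup $F_2$ of finite index, whose elements have degree divisible by $m'$, such that $F_1F_2\setminus F_1$ contains no word of length at most $g$. Take $Y'=F_1F_2\backslash F(\mathcal B)$.
\end{proof}

For $K\geq1$, let
\[T=\{(i,j,c)\mid 1\le i\le K,\ 1\le j\le2^{K+2},\ c\in\Z/2^i\}.\]
Let $\mathsf n$ be the permutation that adds $1$ to $c$. Let $\mathsf y$ cycle the points with $c=0$ in increasing lexicographic order, cycle those with $c=2^{i-1}$ in decreasing order, and fix the rest.

The \emph{filter} is $Y'\times T$. A letter moves the first coordinate. It applies $\mathsf y$ to the second coordinate if the first arrives at $*$, and $\mathsf n$ if the first arrives at another point of degree $0$. The group $\Psi$ acts on the first coordinate.

We install the filter in a line using two gates. The point $(*,(1,1,0))$ goes to the left, and the point $(*,(K,2^{K+2},2^{K-1}))$ to the right, of a finite region that we call the \emph{inside}. It will not matter how the inside is permuted. Under a legal sequence, a particle delivered to a gate meets only $\mathsf y$, so it leaves by the same gate after a fixed time.

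\begin{Lemma}\label{l:filter}
Given $\varepsilon>0$, the following holds for large $K$. Let $v$ be a word of length $n$ with at most $\varepsilon n$ negative letters. Suppose that its reduced form $y$ has at most $\varepsilon n$ occurrences of legal words of length $m'-m$. Then, while $v$ is applied, at most $40\varepsilon n$ particles pass through the filter from the outside to the inside.
\end{Lemma}
\begin{proof}
Call the trajectory of a point of $Y'$ a \emph{lane}, and call the exponent sum of $\mathsf n$ along it its \emph{counter}. First consider $y$. At each time $\tau$ exactly one lane visits $*$. We call $\tau$:
\begin{itemize}
\item \emph{marked} if $y$ continues with a legal word of length $m'-m$ or the inverse of one;
\item \emph{slow} if the degree rises by less than $(\tau'-\tau)/2$ on some interval $[\tau,\tau']$;
\item \emph{stale} if the visiting lane has the same counter at some time $\tau'\ge\tau+g$.
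\end{itemize}
There are at most $2\varepsilon n$ marked times. In an interval witnessing slowness, more than a quarter of the letters are negative. Covering the slow times greedily by disjoint such intervals shows that there are at most $4\varepsilon n$ of them.

Let $\tau$ be stale but not slow, and put $n_1=\tau'-\tau$. The lane must visit $*$ at least $n_1/2m'-1\ge7n_1/g$ times in $[\tau,\tau']$. By Lemma~\ref{l:hall}(2), at most $n_1/g+1\le2n_1/g$ of these visits are unmarked. So most of them are marked. A greedy covering in each lane now shows that there are at most $8\varepsilon n$ stale times in all.

Each letter of $v$ applies $\mathsf y^{\pm1}$ in exactly one lane. Call this application \emph{exceptional} if the letter cancels in $y$, or if the visit to $*$ that it begins or ends is stale. There are at most $18\varepsilon n$ exceptional applications. In each lane, at most $2g$ other applications occur at any one value of the counter.

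Cut $v$ into windows of length $2^K$. For a window and a lane, let $f(c)$ be the exponent sum of the applications of $\mathsf y$ at counter values congruent to $c\in\Z/2^K$. Write $f=f'+f''$, where $f''$ collects the exceptional ones. Then $|f'|\le4g$. Let $E_i$ denote averaging over the cosets of $2^i\Z/2^K\Z$.

A particle that passes through the filter must go from $j=1$ to $j=2^{K+2}$ for each $i$. So there is a window during which its coordinate $i$ is constant and it goes from $j\le2^{K+1}$ to $j>2^{K+1}$. Such particles with the same lane and the same coordinate $c$ undergo the same displacement in $j$, and its absolute value bounds their number. These absolute values sum over $c\in\Z/2^i$ to $2\|(E_i-E_{i-1})f\|_1$, to which $f''$ contributes at most $2\|f''\|_1$. The operators $E_i-E_{i-1}$ are mutually orthogonal projections, so
\[\frac1K\sum_{i=1}^K\|(E_i-E_{i-1})f'\|_1\le\frac{2^{K/2}\|f'\|_2}{\sqrt K}\le\frac{4g\,2^K}{\sqrt K}.\]
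Sum over windows and lanes, and average over $i$. The number of passing particles is at most $8g|Y'|n/\sqrt K+36\varepsilon n$.
\end{proof}

\section{Walks}
The following data are fixed until the end of Section~6:
\begin{itemize}
\item a machine $M$ that is alive, with its $L_0$ and $P$;
\item positive integers $n,\rho,e$ and a real number $\eta>0$ with $e\ge\eta\rho$;
\item square matrices $Q_+,Q_-$ over $k\Gamma_n$ whose entries map into $\mathfrak J^e$.
\end{itemize}
Choose cores as in Lemma~\ref{l:agree}, in such a way that a punctual particle spends exactly $r$ steps in either core, where $r\geq L_0$ is a power of $2$. For a letter $a=(c,\mu,c',b)$ write $b=(b^\sigma,b^\beta)$, and call $\bar a=(c,\mu,c',b^\sigma)$ its \emph{visible part}.

In a product of the matrices $Q_+x^\rho$ and $Q_-x^{-\rho}$, substitute $x=\phi_0a_0$ and move all elements of $\Phi$ to the right. The result is described by a finite directed graph. A vertex records a matrix index, an element of $\Phi$ and the progress through the current factor. An edge carries an element $\lambda\in kU^C$ followed by a letter or an inverse letter. Each factor takes $\rho$ edges; the first has $\lambda\in\omega(U^C)^e$ and the others have $\lambda=1$.

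The \emph{value} of a walk in this graph is the product of its edge labels. An entry of a matrix product is then a sum of values of walks, each multiplied by the element of $\Phi$ at its last vertex. This remains true in any machine as in Lemma~\ref{l:agree}. A walk is \emph{expanded} by choosing an element of the support of each $\lambda$.

The \emph{level} of a walk at a given time is the degree accumulated so far. A step between levels $j-1$ and $j$ has \emph{height} $j$. In coordinates moving with the belt, the main line of $M$ consists of $C$ and \emph{cells} indexed by $\Z$. A step of height $j$ exchanges the particle in cell $j$ with the particle in one slot.

\begin{Lemma}\label{l:localtime}
There is $\ell$ such that a walk with nonzero value in $M$ has at most $\ell$ steps of any given height.
\end{Lemma}
\begin{proof}
Let $n_j$ be the number of steps whose height is within $j$ of the given one. They form $q_j\le n_{j+1}-n_j+1$ runs of consecutive steps. These runs involve at most $2j+1+|C|q_j$ particles, and contain at least $n_j/\rho-q_j$ factors from $\omega(U^C)$. By Lemma~\ref{l:capacity},
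\[n_j\le\rho(4j+2)+\rho(2|C|+1)q_j.\]
Choose $j$ maximizing $n_j-4\rho j$. Then $q_j\le4\rho+1$, and so $n_0\le n_j-4\rho j\le2\rho+\rho(2|C|+1)(4\rho+1)$.
\end{proof}

Let $W$ be an interval of at least $2r$ heights. Let $W^\circ$ be $W$ without its first $r$ elements, and let $E(W)$ be $W$ without its last $r$ elements. The maximal runs of steps with heights in $W$, in a walk that starts below $W$ and ends above it, will be treated as a single object.

A \emph{$W$-system} is a sequence $z_1,\ldots,z_q$ of at most $2\ell$ expanded walks with heights in $W$. Each is required to begin and end at an extreme level of $W$, and to have fewer than $\rho(2|W|+2|C|+1)$ steps. Longer runs have value zero before expansion. Let $s_j$ be the sum of $b^\beta$ over all steps of height $j$. We attach three things to a system.

Its \emph{word} is $(s_j+s_{j-r})_{j\in W^\circ}\in A^{W^\circ}$.

Its \emph{type} records $q$, the vertices and the sides of $W$ at which each $z_i$ begins and ends, and the sums $s_j$ for the first $r$ and the last $r$ heights. It also records the following for each $i\le i'$. Tag the visible letters of $z_i\cdots z_{i'}$ by their heights and reduce freely. Record whether the result is empty, or a positive $r$-periodic word crossing $W$ (and which one), or neither. The number of types is bounded independently of $W$.

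Its \emph{wiring} is the labelled permutation of $W\sqcup(C\times\{1,\ldots,q\})$ obtained by running $z_1,\ldots,z_q$ in turn on the cells of $W$, each with its own copy of $C$. A particle is \emph{interior} if it goes from a cell to a cell. We admit only those systems in which each interior particle goes from some cell $j$ to $j+r$ with a label in $U$. Then there are at most $4^{|W|}|W|^{O(1)}$ wirings.

The \emph{weight} of a wiring is the product of the values of $\chi$ on the labels of its interior particles. The \emph{reduced wiring} is obtained by deleting the interior particles and, for the others, forgetting an initial cell if it lies in $E(W)$ and a final cell if it lies in $W^\circ$. The number of reduced wirings is bounded independently of $W$.

\begin{Lemma}\label{l:replace}
Consider an expanded walk from below $W$ to above $W$ whose runs form a $W$-system. Suppose that its visible word reduces to a positive word that is $r$-periodic on $W$, and in which $(c,\mu)$ is $r$-periodic throughout, with $r$ distinct slots. Replace the system by any system of the same type.
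\begin{enumerate}
\item The reduced visible word does not change.
\item The labels acquired on the main line of $M$ depend only on the new wiring.
\item The labels of the particles not starting in $E(W)$ depend only on the reduced wiring. The product of $\chi$ over the labels of the particles starting in $E(W)$ is the weight times a function of the reduced wiring.
\end{enumerate}
\end{Lemma}
\begin{proof}
The free group on the tagged visible letters is the free product of the subgroups with heights in $W$ and outside $W$. A normal form is computed by deleting trivial syllables and merging their neighbors. The syllables with heights in $W$ that arise are the products $z_i\cdots z_{i'}$, so the type determines the outcome. This proves (1).

By (1), the particle starting in cell $j\in E(W)$ ends in cell $j+r$ with a label in $U$. In particular, the restriction on interior particles holds automatically for this type. Each trajectory is obtained by joining trajectories of the wiring to trajectories of the unchanged parts of the walk, which proves (2). The forgotten cells are precisely the initial and final cells of particles starting in $E(W)$. Hence the reduced wiring determines the labels of all other particles, and the multiset of labels of the non-interior particles starting in $E(W)$. This proves (3).
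\end{proof}

For $w\in A^{W^\circ}$, let $v(w)$ be the formal sum over $k$ of the pairs (type, wiring) of all systems with word $w$. Let $\bar v(w)$ be obtained by replacing each wiring by its weight times its reduced wiring. Write $|w|$ for the number of nonzero entries of $w$.

\begin{Lemma}\label{l:words}
There are intervals $W_1,W_2$ and sets $\Sigma_i\subseteq A^{W_i^\circ}$ of words supported on $P$ with the following properties, where $E$ consists of two copies of $E(W_1)$.
\begin{enumerate}
\item $\Sigma_1=\{w_1,w_1'\}$ with $\bar v(w_1)=\bar v(w_1')$ and $|w_1|\ne|w_1'|$.
\item All words in $\Sigma_2$ have the same number of nonzero entries. There is a map $\gamma=(\gamma^-,\gamma^+)\colon\Sigma_2\to k^E\times k^E$ all of whose fibers have odd size, and the sum of $v(w)\otimes v(w)$ over a fiber is the same for all fibers.
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $k$ is finite, $\bar v$ takes boundedly many values. This gives (1) for a long $W_1$.

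Among any $p(d+1)^2$ vectors of $k^d$ there are $p$ disjoint subfamilies of odd size with equal sums. Indeed, append a coordinate $1$ to each vector, and remove a basis of the span of the remaining vectors $p(d+1)$ times. The spans are nonzero and decreasing, so $p$ of them coincide. Express one vector with last coordinate $1$ in each of these $p$ bases.

Apply this with $p=4^{|E|}$ to the vectors $v(w)\otimes v(w)$, where $w$ has support exactly $P\cap W_2^\circ$. Here $d\le16^{|W_2|}|W_2|^{O(1)}$. For long $W_2$ there are at least $(2^{17}-1)^{|W_2|/2}$ such words, which is enough.
\end{proof}

\section{The next machine}
Let $h$ be a large power of $2$, and put $L=16h$ and $m=16L$. Translating by multiples of $L_0$, we may assume that $W_1$ and $W_2$ are disjoint subsets of $(h+1,2h)$. Identify $E$ with $E(W_1)\cup(E(W_1)+8h)$, and choose $j_0\in P\cap(12h,13h)$. Call an integer \emph{used} if it is congruent modulo $L$ to $j_0$ or to an element of some $W_i^\circ$ or $W_i^\circ+8h$. We take $h$ so large that the set $P'$ of unused elements of $P$ has density greater than $1/2$.

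Fix a nonzero element $\mathbf1\in A$. A sequence of visible letters is \emph{regular} if:
\begin{itemize}
\item $(c,\mu,c')$ is $r$-periodic, and each of $c,c'$ takes $r$ distinct values;
\item $b_j^\sigma+b_{j-r}^\sigma$ equals $\mathbf1$ on one residue class modulo $L$, and $0$ elsewhere.
\end{itemize}
The elements of that class are the \emph{markers}, and a \emph{period} runs from one marker to the next. Regular sequences are $m$-periodic, and $\Phi$ preserves regularity.

\subsection*{The tester}
Put $\mathcal M=k^{C'}\oplus A$. For a letter $a$, set $[a]^\sigma=(\delta_{c'},b^\sigma)$ and $[a]^\beta=(\delta_{c'},b^\beta)$ in $\mathcal M$. Each of these two maps is equivariant for a linear action of $\Phi$ on $\mathcal M$ that fixes $A$ pointwise. We write $\mathcal M^\sigma$ and $\mathcal M^\beta$ for the two modules.

The tester has a clock in $\Z/m$, a control register in $(\mathcal M^\sigma)^{\Z/L}$, two word registers in $(\mathcal M^\beta)^{W_1^\circ}$ and $(\mathcal M^\beta)^{W_2^\circ}$, a flag in $k$, and two output registers in $\mathcal M^\beta$. Each letter advances the clock, and \emph{tick} $i$ takes it from $i-1$ to $i$. To \emph{add the difference at $i$} to a register means to add the vector of the current letter at ticks $i-r$ and $i$. The registers change as follows.
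\begin{itemize}
\item[(T1)] For $i\in(2L,3L]\cup(12L,13L]$, add the difference at $i$ to entry $i$ of the control register.
\end{itemize}
The remaining rules apply only when the control register has one entry $\mathbf1$ and all other entries $0$. Let $i_0\in(4L,5L]$ represent the index of that entry.
\begin{itemize}
\item[(T2)] For $j\in W_s^\circ$, add the differences at $i_0+j$ and $i_0+j+8h$ to entry $j$ of word register $s$.
\item[(T3)] At tick $i_0+5h$, add $1$ to the flag unless the word registers lie in $\Sigma_1$ and $\Sigma_2$.
\item[(T4)] Add the difference at $7L$ to the first output register if $-i_0\equiv j_0\pmod L$, and to the second if $-i_0$ is unused.
\end{itemize}
We regard the $A$-components of the output registers as a label in $D$. Let $Y$ be the set of states of everything else, with base point $*=0$. The rules are $\Phi$-equivariant. No register changes while the clock is within $L$ of $0$; we call this the \emph{blind zone}. Each tick is triangular in the registers and $m$ is a power of $2$, so the letters generate a $2$-group $N_Y\le\Sym(Y)$.

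We use five copies of $Y$. The \emph{output copy} has the labels in $D$ just described. The other four change a label only at tick $i_0+5h$, and only if $-i_0$ is congruent modulo $L$ to some $\epsilon\in E$. In that case:
\begin{itemize}
\item the left and right \emph{inner copies} multiply it by $\pi^{\gamma^-_\epsilon(w)}$ and $\pi^{\gamma^+_\epsilon(w)}$, respectively, provided that the second word register holds some $w\in\Sigma_2$;
\item the two \emph{outer copies} multiply it by $\pi'$.
\end{itemize}
On these four copies $\Phi$ acts with trivial labels. The group
\[N=(D\wr_YN_Y)\times(\langle\pi\rangle\wr_YN_Y)^2\times(\langle\pi'\rangle\wr_YN_Y)^2\]
is a finite $2$-group. Fix $R$ with $\omega(N)^R=0$.

\subsection*{Traces}
A word in the letters moves each point of $Y$ along a trajectory, which we again call a lane and name by its starting point. Let $\mathcal B=\bar{\mathcal A}\times Y$. The \emph{trace} of the word is obtained by replacing each $a^{\pm1}$ by $(\bar a,y)^{\pm1}$, where $y$ is the lane that is at $*$ at the upper end of that step.

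Let $Z$ consist of the $m$-periodic sequences in $\mathcal B$ with regular visible part. It is invariant under $\Psi=\Phi\times\Sym(Y)$. Let $q\ge80R$ be a large power of $2$, and put $B=qL$ and $\varepsilon=\eta/100$. Take $Y'$ and the filter from Section~3, with $m'\ge2B+m$ and with $K$ as in Lemma~\ref{l:filter}.

A letter $a$ acts on $Y'$ and on the filter by its image in $\Sym(Y)\le\Psi$, followed by $(\bar a,*)$. Consequently a word acts as its trace followed by its image in $N_Y$. An element $\phi\in\Phi$ acts as $(\phi,\phi|_Y)\in\Psi$.

\subsection*{Installation}
On the main line of $M$, install the two inner copies on either side of the core, then the outer copies, and outermost the filter. Consider a particle that spends $m$ steps in each copy and $r$ steps in the core, and that enters the core at step $j$. Choose the gates so that it is delivered to the left inner copy at step $j-B/16-5L$, to the right inner copy at step $j+B/16-5L$, and to the outer copies at steps congruent to $j$ modulo $L$. The inner gates are then more than $B/32$ from the core.

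For the auxiliary line take a new copy of $\Z$, and install in it the output copy followed by $Y'$. Adjoin $C'$, on which $\Phi$ acts as before and the letters act trivially. On both lines, place each gate other than the two inner ones at distance more than $4B$ from all other gates.

Setting $x_d=\phi_da_0$ defines a machine $M'$. The positions of the gates have the following effect when the visible sequence is regular. Call the particles that enter the core at steps $j+\epsilon$, where $j$ is a marker and $\epsilon\in E$, the \emph{target particles} of the period starting at $j$. Only target particles are relabelled by the four copies. The left inner copy relabels them using the period that starts at $j-B/16$, and the right inner copy using the period that starts at $j+B/16$.

\begin{Prop}\label{p:alive}
The machine $M'$ is alive and agrees with $M$ on $\Gamma_n$.
\end{Prop}
\begin{proof}
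The second claim follows from Lemma~\ref{l:agree}.

Moving the elements of $\Phi$ outward from time $0$ turns an input into a sequence of letters, the same for both machines. The input is punctual in $M$ exactly when the first condition for regularity holds, and its output is then $(\sigma_j,\beta_j)=b_j+b_{j-r}$. Call the input \emph{accepted} if the visible sequence is regular and, in each period and for $s=1,2$, the restrictions of $\beta$ to $W_s^\circ$ and $W_s^\circ+8h$ are the same word of $\Sigma_s$. For a regular sequence, the rules show that this holds exactly when every lane at $*$ is at $*$ again $m$ steps later. Hence an input is accepted if and only if its trace lies in $Z$.

A particle on the new auxiliary line spends at least $m$ steps in the output copy and at least $m'$ steps in $Y'$. By Lemma~\ref{l:hall}(1), all particles achieve the least possible delay if and only if the input is accepted. For an accepted input, all particles on the main line also have the same delay. We prescribe these two delays.

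Let the input be accepted. By (T4), its new output $(\sigma',\beta')$ consists, up to a shift, of the restrictions of $\beta$ to the position $j_0$ and to the unused positions of each period. A target particle with label $u$ in $M$ has label $\pi'\pi^{i}u\pi^{i'}\pi'$ in $M'$, where $i$ and $i'$ are the relevant coordinates of $\gamma^-$ and $\gamma^+$. This label lies in $U$ exactly when $i=i'$. All other labels are unchanged.

Now fix a multiple $n'$ of $L$ and an $n'$-periodic new output, with $\sigma'\ne0$ supported on $j_0+L\Z$ and $\beta'$ supported on $P'$. Then $\sigma'$ determines the markers, and hence $\sigma$. The old outputs giving $(\sigma',\beta')$ correspond to a choice of one word of $\Sigma_1$ and one of $\Sigma_2$ in each of $n'/L$ periods. Apply \eqref{eq:alive} to each of them.

The fibers of $\gamma$ are odd, and each coordinate of each $\gamma^\pm$ belongs to exactly one target particle modulo $n'$. So summing over $\Sigma_2$ replaces the factor $\zeta$ of each target particle by $\pi'(\zeta+\pi\zeta\pi)\pi'=\zeta$. We obtain \eqref{eq:alive} for $M'$ with
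\[\kappa'=\kappa\,t^{|\sigma'|}\bigl(t^{2|w_2|}(t^{2|w_1|}+t^{2|w_1'|})\bigr)^{n'/L}\neq0,\]
where $w_2$ is any word of $\Sigma_2$.
\end{proof}

\section{Cancellation}
Values of walks are now taken in $M'$. By Lemma~\ref{l:capacity}, only finitely many walks confined to a bounded range of levels have nonzero value. The proof of Lemma~\ref{l:localtime} applies in $M'$ to walks whose range is smaller than the distance from the core to the gates.

Consider a walk that starts at level $0$, stays above $-B$, and ends on first reaching $B$. We call it \emph{cancellable} if it satisfies two further conditions.
\begin{itemize}
\item[(C1)] Its reduced trace has exactly one letter of each height in $(B/4,3B/4]$, and these letters form a legal word $u$.
\item[(C2)] Its itinerary has at most $2^{-12}q$ descents.
\end{itemize}
Here the \emph{grid} consists of the levels in $[B/4,3B/4]$ congruent modulo $h$ to the markers of $u$. The \emph{itinerary} is the sequence of grid levels visited, with immediate repetitions removed.

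\begin{Prop}\label{p:cancel}
The values of the cancellable walks with given first and last vertices sum to zero.
\end{Prop}
\begin{proof}
Fix $u$ and the itinerary, and let $\mathcal C$ be the resulting class of walks. We show that its values sum to zero.

Call a period \emph{quiet} if there is no descent within distance $2m$ of it. Near a quiet period, the level never falls by $2h$. Consider $q/16$ consecutive periods starting just above $B/2$. Form a triple from each of them and the two periods at distance $B/16$ from it. These triples are disjoint, and a descent spoils at most $67$ periods. So at least $q/80\ge R$ triples consist of quiet periods. Choose $R$ of them.

In the middle period of each chosen triple, declare the translates of $W_1$ and $W_1+8h$ to be \emph{variable}. In the other two periods, do the same with $W_2$ and $W_2+8h$.

The trace of a walk in $\mathcal C$ is a path in the Cayley tree of $F(\mathcal B)$. Let $\tau_j$ be the first time that it reaches the vertex of level $j$ on the segment spelling $u$. If a chosen period starts at $j$, its \emph{piece} is the part of the walk from $\tau_j$ to $\tau_{j+L}$. By quietness, the piece contains all steps whose heights lie in the variable intervals of that period. Discarding walks of value zero and expanding the others, we may assume that these steps form systems. We call the $m$ lanes named in $u$ \emph{active}.

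\smallskip\noindent\emph{Step 1: varying the systems.}
Fix all steps outside the variable intervals, and fix the types of all $6R$ systems, as in some walk of $\mathcal C$. We claim that a choice of systems of these types gives a walk in $\mathcal C$ if and only if, in each chosen period, the two systems have the same word and this word lies in the appropriate $\Sigma_s$.

Make the replacements one period at a time, in order. By Lemma~\ref{l:replace}, the reduced visible word of the piece is unchanged. Between two steps of the piece of equal height, the lane at $*$ stays in the blind zone. So all steps of a given height name the same lane.

Consider an active lane during a passage from $*$ to $*$ that meets the piece. By quietness, it finishes loading its control register before using it, and finishes using it before unloading it. In the same way, all its crossings of tick $i_0+5h$ occur between the two halves of (T2), and their number is odd. Each of its other steps adds the vector of a letter, whichever the direction. Hence the outcome depends only on the sums of the vectors $[a]^\sigma$ and $[a]^\beta$ at each height.

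The visible components of these sums are determined by $u$. The components $s_j$ with $j$ in a variable interval enter (T4) only for the first and last $r$ heights, where the type fixes them. Otherwise they enter only through the words of the two systems, in those lanes that test the given period.

It follows that the reduced trace of the piece is unchanged. If the two words agree and lie in $\Sigma_s$, then all active lanes are in their former states at the end of the piece. The rest of the trace is then only renamed by a permutation fixing the active lanes, so the walk is still in $\mathcal C$. If not, a lane testing this period has a nonzero word register or flag after $m$ ticks, and (C1) fails. This proves the claim.

\smallskip\noindent\emph{Step 2: the value of a walk.}
The parts of the walk before the first piece and after the last are fixed, so we discard them. The remainder is cut into pieces and fixed connecting segments. Each of these has a fixed subword of $u$ as its reduced trace.

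Call a particle \emph{idle} if it starts in an inactive lane of one of the five copies of $Y$. An idle particle can leave its copy only during an excursion of the trace away from the segment $u$, and it is back in its lane when the excursion ends. By (C2), such an excursion has range less than $B/64$. So the particle never reaches the core or another gate, and it acquires labels only from its own copy.

To each piece or segment we can therefore assign an element of $N$, consisting of its permutation of $Y$ and the labels acquired by the idle particles. This assignment is multiplicative. Let $y\in N$ be the total product. The underlying permutation of the two lines is determined by the reduced trace and by the image in $N_Y$. Hence $y$ determines this permutation, as well as the labels of the idle particles.

Now consider the other particles. Those within reach of the filter or of $Y'$ acquire no labels, since these sets are too far from the core and the five copies. For the rest, the positions at the ends of each piece do not depend on the systems, by Step~1. So the connecting segments give them fixed labels. During a piece, the labels they acquire in the core are the same as in $M$, and are determined by the two wirings. By Step~1, the labels they acquire in the five copies are fixed, except for the powers of $\pi$ given by $\gamma(w)$ when $w\in\Sigma_2$ is variable.

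Define the \emph{datum} of a piece to be its pair of wirings, together with $\gamma(w)$ if the piece is not in a middle period. We have shown that the value of the walk is a function of $y$ and the $3R$ data, and that the data affect only the labels of non-idle particles.

\smallskip\noindent\emph{Step 3: summing over a triple.}
Hold $y$ and the data of all other triples fixed, and sum this function over the data of all permitted choices of systems in one triple. We claim that the result is zero.

A target particle of the middle period can be taken into the core only by steps of variable height. It passes through the inner copies in the quiet neighborhoods of the other two periods. Any further visit to those copies stays in the blind zone. Its label is therefore
\[\pi^{\gamma^-_\epsilon(w)}\,u_\epsilon\,\pi^{\gamma^+_\epsilon(w')},\]
where $w$ and $w'$ are the words of the first and last periods of the triple, and $u_\epsilon\in U$ is acquired in the middle piece.

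By Lemma~\ref{l:words}(2), restricted to the fixed types, the sum of the data of the first period is a fixed combination of pairs of wirings tensored with the sum of all elements of $k^E\times k^E$. The same holds for the last period. After these two sums, each target label has become
\[(1+\pi)u_\epsilon(1+\pi)=\chi(u_\epsilon)(u_1+u_2)(1+\pi).\]
By Lemma~\ref{l:replace}(3), the result depends linearly on the weighted reduced wirings of the two middle systems. The sum of these is a component of
\[\bar v(w_1)\otimes\bar v(w_1)+\bar v(w_1')\otimes\bar v(w_1')=0.\]
This proves the claim.

\smallskip\noindent\emph{Step 4: conclusion.}
For the $i$th piece, let $X_i$ be the sum, over the permitted pairs of systems, of its element of $N$ tensored with its datum. By Steps~1 and~2, the sum that we want is a linear function of $X_1\cdots X_{3R}$, where the factors in $kN$ are multiplied and the data are tensored. We absorb the fixed segments into the neighboring $X_i$.

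Write $X_i=X_i'+X_i''$, where $X_i'$ is obtained by replacing each element of $N$ by $1$. Then $X_i''$ has coefficients in $\omega(N)$. Expand the product. A term in which some triple contributes three factors $X_i'$ maps to zero by Step~3. Every other term has at least $R$ factors $X_i''$, and vanishes because $\omega(N)^R=0$.
\end{proof}

We now combine this with the filter. Put $\delta=\min(2^{-20}\varepsilon,1/10)$. It is important that $\delta$ depends only on $\eta$.

\begin{Prop}\label{p:gain}
Let $\Lambda$ be sufficiently large, and let $I$ be $(-\Lambda,\Lambda)$ or $(0,2\Lambda)$. Sum the products of the matrices $Q_\pm x^{\pm\rho}$ along all nearest-neighbor paths in $\Z$ from $0$ to $\Lambda$ whose intermediate points lie in $I$. In $M'$, the entries of this sum lie in $\mathfrak J^{e'}$, where $e'=\lceil(1+\delta)e\Lambda\rceil$.
\end{Prop}
\begin{proof}
Put $n_1=\rho\Lambda$, and express the sum through walks. For $j\geq 1$ with $(j+1)B<n_1$, the \emph{$j$th section} of a walk runs from its first visit to $jB$ to its first visit to $(j+1)B$. Given their end vertices, the sections can be chosen independently, and any cancellable walk can be used for any of them. By Proposition~\ref{p:cancel}, we may omit all walks with a cancellable section.

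A walk with more than $(1+\delta)n_1$ steps has value in $\mathfrak J^{e'}$. It remains to show that a shorter walk with no cancellable section has value zero. Such a walk has at most $\delta n_1/2$ downward steps.

Call $j$ \emph{calm} if at most $2^{-16}B$ downward steps have heights in $((j-1)B,(j+1)B]$. Suppose that $j$ is calm and that a legal subword of the reduced trace crosses $[jB,(j+1)B]$. Then the $j$th section stays above $(j-1)B$, and it contains every step with height in the middle half of $[jB,(j+1)B]$. The reduced trace crosses this middle half only once, since a second crossing needs $B/4$ downward steps. So (C1) holds for the section. Each descent needs $h$ downward steps, so (C2) holds as well. This is a contradiction.

At most $2^{16}\delta n_1/B$ indices fail to be calm, and $m'-m\ge2B$. Hence the reduced trace has at most $2^{16}\delta n_1+\delta n_1+O(B)\le\varepsilon n_1$ occurrences of legal words of length $m'-m$. By Lemma~\ref{l:filter}, at most
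\[O(1)+40\varepsilon(1+\delta)n_1<\eta n_1/2\]
distinct particles visit the core. The walk contains at least $\Lambda$ factors from $\omega(U^C)^e$, and $e\Lambda\ge\eta n_1$. Its value is zero by Lemma~\ref{l:capacity}.
\end{proof}

\section{Proof of Theorem~A}
Let $\mathfrak I$ be the ideal of $k\Gamma$ generated by $\omega(U)$. A machine distinguishes elements of different degrees. Hence an identity between elements of $k[t]\Gamma$ that holds in one machine holds in every machine that agrees with it on a sufficiently large $\Gamma_n$.

\begin{Prop}\label{p:invert}
Let $M$ be alive, let $n\geq1$ and let $\alpha\in\mathfrak I$. There is a machine that is alive and agrees with $M$ on $\Gamma_n$, in which $1+\alpha$ has a left inverse in the image of $k\Gamma$.
\end{Prop}
\begin{proof}
Whenever we change machines, we first enlarge $n$ so as to keep the identities already obtained.

Choose $\rho\geq1$ such that $\alpha$ is supported in degrees from $-\rho$ to $\rho$. The elements $1,x,\ldots,x^{\rho-1}$ are a basis of $k\Gamma$ as a left module over the subalgebra spanned by the elements of degree divisible by $\rho$. Right multiplication by $\alpha$ has a matrix $Q_+x^\rho+Q_0+Q_-x^{-\rho}$, where the entries of $Q_\pm$ and $Q_0$ lie in $\mathfrak I$ and have degree $0$. By Lemma~\ref{l:capacity}, $Q_0$ is nilpotent in $M$. Multiplying on the left by the inverse of $1+Q_0$, we reduce to making a matrix
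\[1+Q_+x^\rho+Q_-x^{-\rho}\]
left invertible, where the entries of $Q_\pm$ map into $\mathfrak J^e$ with $e=1$. Fix $\eta=1/\rho$, and hence $\delta$.

We describe a step that increases $e/\rho$. Let $^*$ denote transposition combined with $g\mapsto g\inv$; it preserves the powers of $\mathfrak J$. Construct $M'$ for the direct sum of $Q=Q_+x^\rho+Q_-x^{-\rho}$ and $Q^*$, which has the same form. For large $\Lambda$, let $\Theta$ be the sum of the products along all paths that start at $0$ and stay in $(-\Lambda,\Lambda)$. This is a finite sum in $M'$. It telescopes to give
\[\Theta(1+Q)=1+Q'_+x^{\rho\Lambda}+Q'_-x^{-\rho\Lambda},\]
where the last two terms are the sums over the paths stopped on reaching $\Lambda$ and $-\Lambda$. The entries of $Q'_\pm$ come from $k\Gamma_{n+\rho\Lambda}$.

By Proposition~\ref{p:gain}, these entries map into $\mathfrak J^{e'}$ with $e'\ge(1+\delta)e\Lambda$. For $Q_-'$, apply the proposition to $Q^*$ and the reversed paths, with $I=(0,2\Lambda)$. It now suffices to make the new matrix left invertible, and the ratio $e/\rho$ has been multiplied by at least $1+\delta$.

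After finitely many steps the ratio is at least $5$. If $\Lambda$ is large in the last step, then $Q'_+$ and $Q'_-$ map to zero by Lemma~\ref{l:capacity}(2).
\end{proof}

\begin{proof}[Proof of Theorem~A]
Enumerate $\mathfrak I=\{\alpha_1,\alpha_2,\ldots\}$. Lemma~\ref{l:alive} and Proposition~\ref{p:invert} give machines $M_i$ that are alive, elements $\theta_i\in k\Gamma$ and integers $n_1<n_2<\cdots$ such that:
\begin{itemize}
\item $\theta_i(1+\alpha_i)=1$ in every machine that agrees with $M_i$ on $\Gamma_{n_i}$;
\item $M_{i+1}$ agrees with $M_i$ on $\Gamma_{n_i}$.
\end{itemize}
Let $G$ be the quotient of $\Gamma$ by the elements that are trivial in $M_i$ for all large $i$. Each $1+\alpha_i$ is left invertible in $kG$, so the image of $\mathfrak I$ lies in $J(kG)$.

An identity $\alpha(t)^j=0$ in $k[t]G$ would hold in some $M_i$, contrary to Lemma~\ref{l:alive}. So $\alpha(t)$ is not nilpotent. It is homogeneous of degree $1$, so an inverse of $1+\alpha(t)$ would have $\alpha(t)^j$ as its component of degree $j$ for every $j\geq0$. Thus $1+\alpha(t)$ is not invertible in $k[t]G$.

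Write $\alpha(t)=a+tb$, with $a$ and $b$ in the image of $\mathfrak I$, and put $c=(1+a)\inv b$. Then $c$ lies in the image of $\mathfrak I$, and
\[1+\alpha(t)=(1+a)(1+tc).\]
Therefore $c$ is an element of $J(kG)$ that is not nilpotent.
\end{proof}

\section{Proof of Theorem~B}
Let $G$ be the group just constructed, and let $V$ be the normal closure of the image of $U$. The corresponding subgroup is an elementary abelian $2$-group in every machine, and hence so is $V$. The image of $\Gamma_{n_i}$ in $G$ is isomorphic to its image in $M_i$, which is finite. So the kernel of $\deg\colon G\to\Z$ is locally finite.

The image of $\mathfrak I$ is $\omega(V)kG$. It contains the element $c$ found above, which proves (1).

If $K$ is algebraic over $k$, then $K\otimes_kJ(kG)\subseteq J(KG)$; see~\cite[\S5]{Lam}. Hence $\omega(V)KG\subseteq J(KG)$. If instead $t\in K$ is transcendental over $k$, then $\alpha(t)\in\omega(V)KG$ is homogeneous of degree $1$ and not nilpotent. As before, $1+\alpha(t)$ is not invertible in $KG$, so $\alpha(t)\notin J(KG)$. This proves (2).\qed

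\end{document}
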